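\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Hk}{\mathcal{H}^k}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SF}{\mathbf{S}}
\newcommand{\vare}{\varepsilon}
\newcommand{\rstr}{\,\llcorner\,}
\newcommand{\Slice}{\operatorname{Slice}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{Vol}}

\begin{document}

\title{Sliced Fillings and a Convergence Theorem for Yang--Mills--Higgs Widths}
\author{Claude}
\date{Autonomous unpublished manuscript}

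\begin{abstract}
We prove that the min-max values of the self-dual $U(1)$ Yang--Mills--Higgs energies on a closed oriented Riemannian manifold converge to $2\pi$ times the Almgren--Pitts widths in codimension two. This was conjectured by Parise, Pigati and Stern, and we obtain it for families with any number of parameters. We also show, in every codimension, that forbidding concentration of mass does not change a width. Both proofs glue nearby cycles along iterated slices of their fillings by distance functions.
\end{abstract}

\maketitle

\section{Introduction}

We compare two min-max values on a closed connected Riemannian manifold $M$ of dimension $n\ge3$. We assume that $M$ is oriented whenever line bundles are involved. A parameter space $X$ is a union of faces of a dyadic grid in some cube $[0,1]^m$. We give it the standard (Freudenthal) triangulation of that grid or of a finer one. Mass is denoted by $\mass$ and the flat norm by $\Fl$.

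\begin{defn}\label{defn-width}
A family of $k$-cycles is a flat continuous map $\Phi$ of bounded mass from $X$ to the $k$-cycles of $M$. It has no concentration of mass if $\sup_{x,y}\|\Phi(x)\|(B(y,r))\to0$ as $r\to0$. A family of integral $(n-2)$-cycles sweeps out a class $c(\Phi)\in H^2(M\times X;\Z)$, recalled in Definition~\ref{defn-class}. The Almgren--Pitts width of a class $c$ is
\begin{equation}
W(c)=\inf_{c(\Phi)=c}\ \sup_{x\in X}\mass(\Phi(x)).
\end{equation}
\end{defn}

The same classes describe line bundles, and this gives a second width:

\begin{defn}\label{defn-ymh}
Let $\LL\to M\times X$ be a Hermitian line bundle, smooth along $M$, with $c_1(\LL)=c$. A family of pairs consists of sections $u_x$ and unitary connections $\nabla_x$ of $\LL|_{M\times\{x\}}$ which are continuous in $x$ in the $C^\infty$ topology. We set
\begin{equation}
E_\vare(u,\nabla)=\int_M |\nabla u|^2+\vare^2|F_\nabla|^2+\frac{(1-|u|^2)^2}{4\vare^2},
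\qquad W_\vare(c)=\inf\ \max_{x\in X}E_\vare(u_x,\nabla_x),
\end{equation}
where $F_\nabla$ is the curvature and the infimum is over all families of pairs.
\end{defn}

Our main result is that these agree in the limit:

\begin{thm}\label{thm-main}
For every $X$ and every $c\in H^2(M\times X;\Z)$,
\begin{equation}
\lim_{\vare\to0}W_\vare(c)=2\pi W(c).
\end{equation}
\end{thm}

Parise, Pigati and Stern \cite{PPS} proved the lower bound for one and two dimensional spheres of parameters, and conjectured that equality holds. Theorem~\ref{thm-main} proves their conjecture and extends both inequalities to all parameter spaces. It also identifies the two spectra:

\begin{cor}\label{cor-spectrum}
Fix $p\ge1$ and $c_0\in H^2(M;\Z)$. Let $\omega_p$ and $\omega_p^\vare$ be the infima of $W(c)$ and $W_\vare(c)$ over all $X$ and all $c$ which restrict to $c_0$ on each $M\times\{x\}$ and satisfy $(c|_{\{y\}\times X})^p\neq0$. Then $\omega_p^\vare\to2\pi\omega_p$ as $\vare\to0$.
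\end{cor}

Both directions rely on an interpolation theorem, which holds in every codimension. Call cycles $z_v$, indexed by the vertices of $X$, \emph{$\delta$-fine} if $\Fl(z_v-z_w)\le\delta$ for every edge $vw$.

\begin{thm}\label{thm-interp}
Let $1\le k<n$, and take coefficients in $\Z$ or a finite cyclic group. Given $m$, $L$ and $\eta>0$ there is $\delta>0$ as follows. If $X\subset[0,1]^m$ and the $k$-cycles $z_v$ are $\delta$-fine with $\mass(z_v)\le L$, then there is a family $\Phi$ with no concentration of mass such that
\begin{equation}
\mass(\Phi(x))\le L+\eta\quad\text{and}\quad \Fl(\Phi(x)-z_v)\le\eta
\end{equation}
whenever $x$ and $v$ lie in a common simplex.
\end{thm}

\begin{rmrk}\label{rmrk-variants}
Consequently $W(c)$ is unchanged if concentration of mass is forbidden, or if one uses Pitts' discrete families which are fine in the mass norm. Theorem~\ref{thm-main} also holds for families with a base point, which is the setting of \cite{PPS}. We check these statements at the ends of Sections~\ref{sec-conc} and~\ref{sec-limit}.
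\end{rmrk}

\section{Examples}

\begin{example}\label{ex-vortex}
On $\R^2$ with polar coordinates $(r,\vartheta)$, take $u=f(r)e^{i\vartheta}$ and $\nabla=d-i\alpha(r)\,d\vartheta$. Then
\begin{equation}\label{eq-model}
E_1(u,\nabla)=2\pi\int_0^\infty\Big(f'^2+\frac{f^2(1-\alpha)^2}{r^2}+\frac{\alpha'^2}{r^2}+\frac{(1-f^2)^2}{4}\Big)r\,dr .
\end{equation}
The degree one vortex has this form. It has energy $2\pi$, and $1-f$, $1-\alpha$ and their derivatives decay exponentially \cite{JT}. By truncation we obtain profiles with energy arbitrarily close to $2\pi$ and the following properties. The function $f$ is Lipschitz, $0\le f\le1$, $f(0)=0$, and $f=1$ for large $r$. Moreover $\alpha(r)=\int_{B(0,r)}\kappa_2$ for a radial $\kappa_2\in C_c^\infty(\R^2)$ of integral one.
\end{example}

\begin{example}
Let $Z$ be a closed $k$-dimensional submanifold of a Euclidean ball and $Z'$ a small disjoint translate. One can join them by adding to $Z$ a growing homothetic copy of $Z'-Z$. Near the end of this path the mass is almost $3\mass(Z)$, however close $Z'$ is to $Z$. So we will switch from one cycle to another in one small cell at a time.
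\end{example}

\begin{example}
Let $Z_j$ be a round $k$-sphere in $\R^n$ with multiplicity $j$ and total mass one. Then $\Fl(Z_j)\to0$. Assigning $0$ or $Z_j$ to the vertices in any pattern gives a $\delta$-fine family when $j$ is large. All of the mass may lie in one cell, so switching cell by cell is not enough. Multiplicity causes a second problem. Multiplying the field of Example~\ref{ex-vortex} by $j$ multiplies the magnetic energy by $j^2$ rather than $j$.
\end{example}

\begin{example}
Let $M$ be the round sphere $S^n$, let $X=\partial[0,1]^3$, and let $c$ generate $H^2(X;\Z)$. Almgren's lower bound (see the introduction of \cite{Guth}) and the sweepout by parallel spheres give $W(c)=\vol(S^{n-2})$. Hence $W_\vare(c)\to2\pi\vol(S^{n-2})$.
\end{example}

\section{Flat Convergence and Families of Cycles}

Min-max theory for cycles is due to Almgren and Pitts \cite{Alm,Pitts}. In codimension one, Guaraco \cite{Gua} and Gaspar--Guaraco \cite{GG} bounded the Allen--Cahn min-max values from below by the widths, and Dey \cite{Dey} proved equality. In codimension two, Pigati and Stern \cite{PS} showed that critical points of $E_\vare$ with bounded energy concentrate on stationary integral varifolds. Parise, Pigati and Stern \cite{PPS} then proved $\Gamma$-convergence, which includes the upper bound for a single cycle. Shibata \cite{Shi} has used these min-max values to construct symplectic capacities.

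Interpolation by local switching and radial contraction goes back to \cite{Alm,Pitts}. Marques--Neves \cite{MN} and Liokumovich--Marques--Neves \cite{LMN} developed it for families with no concentration of mass. Zhou \cite{Zhou} removed that hypothesis for boundaries of sets. Guth--Liokumovich \cite{GL} and Staffa \cite{Sta} approximate by localized families in all codimensions. For $k\geq1$ their sharp mass bounds again assume no concentration, and without it the bound in \cite{GL} loses a constant factor.

We slice by distance functions, as in Sormani's sliced filling volume \cite{Sor}, and use the same standard inequality. For distance functions $\rho_1,\dots,\rho_j$ and a chain $T$,
\begin{equation}\label{eq-slice}
\int_{\R^j}\mass\big(\Slice(T,\rho_1,\dots,\rho_j,t_1,\dots,t_j)\big)\,dt\le\mass(T).
\end{equation}
Each slice of $T$ fills the corresponding slice of $\partial T$. Sormani integrates the filling volumes of such slices to get a lower bound on volume which survives flat convergence. We apply \eqref{eq-slice} to the small fillings between nearby cycles, and use their slices as the seams along which the cycles are glued.

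By Nash's theorems, after an arbitrarily small change of metric, $M\subset\R^N$ is a nonsingular component of a real algebraic set, with the induced metric \cite{Nash}. Such a change multiplies masses and energies by factors arbitrarily close to one, so we make it when needed. Balls are taken in the ambient distance, and $\pi$ is the nearest point projection to $M$. Constants $C$ depend only on $M$, $m$ and the coefficients. Note that each vertex of $X$ lies in at most $C$ simplices.

We use the following standard facts.

\begin{lem}\label{lem-standard}
\begin{enumerate}
\item For small $\delta$, a $\delta$-fine family extends to a chain map $\phi$ from the simplicial chains of $X$ to chains in $M$, raising dimension by $k$, with $\phi(v)=z_v$ and $\mass(\phi(\tau))\le C\delta$ when $\dim\tau\ge1$.
\item All $\phi(\tau)$ may be taken semialgebraic, after changing each $z_v$ arbitrarily little in the flat norm and $\|z_v\|$ arbitrarily little in the weak topology.
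\item A compact semialgebraic set $\Sigma$ of dimension at most $k$ satisfies $\Hk(\Sigma\cap B(y,r))\le Kr^k$ for some $K$, and is a finite union of Lipschitz images of $k$-cubes.
\item A compact subset $P$ of a finite union of Lipschitz images of $k$-cubes is covered by $C(\Hk(P)+o(1))r^{-k}$ balls of radius $r$, as $r\to0$.
\end{enumerate}
\end{lem}

Part (1) is Almgren's repeated use of the isoperimetric inequality \cite{Alm}. For (2), carry it out with polyhedral chains in a tubular neighborhood of $M$, using \cite[4.2.9, 4.2.21, 4.2.26]{Fed}, and apply $\pi$. For (3) see \cite{YC,Gro}. Part (4) follows from \cite[3.2.39]{Fed}.

When $M$ is oriented we view $(n-j)$-currents as $j$-forms with distributional coefficients, so that $d=\pm\partial$. Integral $n$-currents become integer valued $BV$ functions.

\begin{defn}\label{defn-class}
For $k=n-2$, write the chain map of Lemma~\ref{lem-standard} as $(z_v,T_{vw},q_{vww'})$, with
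\[
dT_{vw}=z_w-z_v,\qquad dq_{vww'}=T_{vw}+T_{ww'}+T_{w'v}.
\]
Take convex geodesic balls $U_i$ such that the concentric balls of half the radius cover $M$. Choose integral currents with
\[
dT_{iv}=z_v\ \text{ on }U_i,\qquad dq_{iv,jw}=T_{iv}-T_{jw}+T_{vw}\ \text{ on }U_i\cap U_j,
\]
with $q_{iv,jw}$ antisymmetric. Then the functions
\begin{equation}\label{eq-cocycle}
q_{iv,jw}+q_{jw,lw'}+q_{lw',iv}-q_{vww'}
\end{equation}
are integer constants. They form a \v Cech cocycle for the cover $\{U_i\times O_v\}$, where $O_v$ is the open star of $v$. Its class in $H^2(M\times X;\Z)$ is the class of $(z_v)$. For a continuous family, $c(\Phi)$ is the class of its restriction to the vertices of any sufficiently fine triangulation.
\end{defn}

This is the Poincar\'e dual of Almgren's gluing construction. It depends only on the chain homotopy class of $\phi$. Applying the isoperimetric inequality over $X\times[0,1]$ shows that it is independent of choices, and that families which are uniformly close in the flat norm have the same class. For spheres of parameters it determines the homotopy class \cite{Alm}. Neither width changes under $c\mapsto-c$, so the overall sign convention does not matter.

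Locally write $\nabla=d-iA$ and $F_\nabla=dA$. The Jacobian of a pair is
\begin{equation}
J(u,\nabla)=F_\nabla+dj,\qquad j=\langle\nabla u,iu\rangle .
\end{equation}
If $|u|\le1$ then $|J|\le C|\nabla u|^2+(1-|u|^2)|F_\nabla|$, so $\|J\|_{L^1}\le CE_\vare$. We quote one theorem about the energy:

\begin{thm}[{\cite[Theorem 1.2]{PPS}}]\label{thm-PPS}
Let $\vare_i\to0$, and let $(u_i,\nabla_i)$ be smooth pairs on a fixed line bundle over $M$ with $|u_i|\le1$ and $E_{\vare_i}(u_i,\nabla_i)\le2\pi L$. Then a subsequence of $J(u_i,\nabla_i)/2\pi$ converges weakly to an integral $(n-2)$-cycle of mass at most $L$.
\end{thm}

The norm $\|T\|_*=\sup\{T(\omega):\|\omega\|_{C^1}\le1\}$ metrizes weak convergence of currents of bounded mass. On integral cycles of bounded mass it defines the same uniform structure as $\Fl$, by the Federer--Fleming compactness theorem.

\section{Sliced Fillings}\label{sec-slice}

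In this section $k$ and the coefficients are as in Theorem~\ref{thm-interp}. Fix a semialgebraic chain map $\phi$ as in Lemma~\ref{lem-standard}, and an ordering of the vertices of $X$.

Let $R$ be small. Choose $y_1,\dots,y_\ell\in M$ whose $R$-balls cover $M$, and put $\rho_i=|\cdot-y_i|$. Each vertex $v$ receives radii $r_{v,i}\in[R,2R]$ and labels $\xi_{v,i}\in[0,1]$, all uniformly distributed and independent. Its \emph{cells} are
\[
Q_{v,i}=M\cap B(y_i,r_{v,i})\setminus\bigcup_{i'<i}B(y_{i'},r_{v,i'}).
\]
They partition $M$ into sets of diameter at most $4R$. List them in order of increasing label, and let $A_v(j)$ be the union of the first $j$.

\begin{defn}
The sliced filling mass of a simplex $\sigma$ is
\[
\SF(\sigma)=\sum\mass\big(\Slice(\phi(\tau),\rho_{i_1},\dots,\rho_{i_j},r_{w_1,i_1},\dots,r_{w_j,i_j})\big).
\]
The sum is over faces $\tau\subset\sigma$ of positive dimension, $0\le j\le\dim\tau$, distinct vertices $w_1,\dots,w_j$ of $\sigma$, and all $i_1,\dots,i_j$.
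\end{defn}

By \eqref{eq-slice} its expectation satisfies
\begin{equation}\label{eq-expect}
\mathbb E\,\SF(\sigma)\le C(\ell/R)^m\delta .
\end{equation}

A \emph{state} $A$ assigns an integer $0\le j_v\le\ell$ to each vertex, so that the vertices with $j_v>0$ lie in a simplex $\sigma$ and some $j_v$ equals $\ell$. We write $A_v=A_v(j_v)$.

\begin{lem}\label{lem-glue}
Almost surely, one can assign a semialgebraic cycle $Z(A)$ to every state with the following properties.
\begin{enumerate}
\item On an open set, $Z(A)$ depends only on the intersections of the $A_v$ with that set.
\item If $\sigma$ contains the vertices with $j_v>0$, then $Z(A)$ differs from
\[
\sum_{v\in\sigma}z_v\rstr\Big(A_v\setminus\bigcup_{w>v}A_w\Big)
\]
by a chain of mass at most $C\SF(\sigma)$.
\item $\Fl(Z(A)-z_v)\le C\SF(\sigma)$ for every vertex $v$ of such a $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s_vT=\partial(T\rstr A_v)-(\partial T)\rstr A_v$. For a given semialgebraic $T$ and almost all radii, this is the sum over $i$ of the slices $\Slice(T,\rho_i,r_{v,i})$, each multiplied by the jump of the indicator of $A_v$ across the sphere. That jump is $0$ or $\pm1$.

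Let $\sigma$ have vertices $v_0<\dots<v_e$. Starting from $\psi_e=\phi|_\sigma$, we define chain maps $\psi_a$ on $[v_0,\dots,v_a]$ by downward induction. With $v=v_a$ and $\tau\subset[v_0,\dots,v_{a-1}]$, let $v*\tau$ be the cone and set
\[
\mathcal K_a(\tau)=\psi_a(v*\tau)\rstr A_v,\qquad \psi_{a-1}=\psi_a-\partial\mathcal K_a-\mathcal K_a\partial .
\]
This is again a chain map. For a vertex $w$ and a face $\tau$ of positive dimension,
\begin{equation}\label{eq-recursion}
\begin{aligned}
\psi_{a-1}(w)&=\psi_a(w)\rstr(M\setminus A_v)+\psi_a(v)\rstr A_v-s_v\psi_a(v*w),\\
\psi_{a-1}(\tau)&=\psi_a(\tau)\rstr(M\setminus A_v)-s_v\psi_a(v*\tau).
\end{aligned}
\end{equation}
Let $Z(A)=\psi_0(v_0)$.

If $A_v=\emptyset$, the step only forgets $v$. If $A_v=M$, then $\psi_{a-1}$ sends every vertex to $\psi_a(v)$ and every other face to zero, so $Z(A)=\psi_a(v)$. Since some $A_v$ is $M$, it follows that vertices with $j_v=0$ can be deleted, including $v_0$. Thus $Z(A)$ does not depend on $\sigma$.

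The operations in \eqref{eq-recursion} are local, which gives (1). On expanding the recursion, the terms without any $s_v$ give the sum in (2). The other terms are restrictions of the slices counted in $\SF(\sigma)$, each occurring at most $C$ times. The same holds for the terms of each $\mathcal K_a(v_0)$. Since $z_{v_0}-Z(A)=\partial\sum_a\mathcal K_a(v_0)$, and $\SF(\sigma)$ also counts the fillings of the edges, (3) follows.
\end{proof}

We now let the state depend on $x\in X$. Let $\lambda_v(x)$ be the barycentric coordinates, and put $t_v(x)=\min\{1,(m+1)\lambda_v(x)\}$. At each $x$ some $t_v$ equals $1$. Choose an increasing homeomorphism $[0,1]\to[0,\ell]$ taking the $j$-th smallest label of $v$ to $j-\frac12$, and let $N_v(x)$ be the image of $t_v(x)$.

A \emph{box} consists of a simplex $\sigma$ and a \emph{base state} $A$ supported on it, such that the closed set
\[
\{x\in\sigma:\ j_v\le N_v(x)\le j_v+1\text{ for all }v\in\sigma\}
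\]
is nonempty. We use the same word for this set. The boxes cover $X$, and at most $C$ of them contain any point. For $I\subset\{v\in\sigma:j_v<\ell\}$, the \emph{corner} $A+I$ is obtained by adding the next cell at each $v\in I$. Two corners are \emph{adjacent} if they differ at one vertex. The state $(\lfloor N_v(x)\rfloor)_v$ is a corner of every box containing $x$.

\begin{prop}\label{prop-random}
Given $m$, $L$ and $\eta$ there is $\theta>0$, and for each small $R$ there is $\delta>0$, such that the following holds when the $z_v$ are $\delta$-fine and $\mass(z_v)\le L$. Put
\[
\Omega_v=\{y:\|z_v\|(B(y,5R))\ge\theta\},\qquad h_\sigma=\sum_{v\in\sigma}\|z_v\|\rstr\Omega_v .
\]
The radii and labels can be chosen so that for each box $(\sigma,A)$, each $v\in\sigma$, and all adjacent corners $A',A''$,
\begin{equation}\label{eq-discrete}
\|Z(A)\|\le\nu_1+h_\sigma,\qquad \|Z(A')-Z(A'')\|\le\nu_2+2h_\sigma,\qquad \Fl(Z(A)-z_v)\le\eta,
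\end{equation}
for some measures with $\nu_1(M)\le L+\eta$ and $\nu_2(M)\le\eta$.
\end{prop}

\begin{proof}
Let $\mu_v=\|z_v\|\rstr(M\setminus\Omega_v)$. It gives measure at most $\theta$ to every set of diameter at most $4R$. Write $\xi_v(y)$ for the label of the cell of $v$ containing $y$. For a simplex $\sigma$ and numbers $t=(t_w)_{w\in\sigma}$ in $[0,1]$, put
\[
Y_v(t)=\mu_v\{y:\ \xi_v(y)\le t_v,\text{ and }\xi_w(y)>t_w\text{ for all }w\in\sigma\text{ with }w>v\}.
\]
Condition on the radii. Then $\mathbb EY_v(t)=\mu_v(M)\,t_v\prod_{w>v}(1-t_w)$, so $\sum_v\mathbb EY_v(t)\le L$. The events at two points more than $4R$ apart are independent, so the variance of $Y_v(t)$ is at most $L\theta$.

Fix a large integer $q$. Call $\sigma$ bad if $\SF(\sigma)>\theta$, or if $Y_v(t)>\mathbb EY_v(t)+1/q$ for some $v$ and some $t$ with coordinates in $\{0,1/q,\dots,1\}$. By \eqref{eq-expect} and the inequalities of Markov and Chebyshev, this has probability at most
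\[
C(\ell/R)^m\delta/\theta+(m+1)(q+1)^{m+1}q^2L\theta .
\]
We can make this as small as we like by choosing first $\theta$ and then $\delta$. The event depends only on the variables at the vertices of $\sigma$, and $\sigma$ shares a vertex with at most $C$ simplices. The Lov\'asz local lemma \cite{AS} says that finitely many events, each of probability at most $1/(e(C+1))$ and each independent of all but $C$ of the others jointly, are avoided with positive probability. So we may choose the data with no bad simplex.

For arbitrary $t$, round $t_v$ up and the other coordinates down to multiples of $1/q$. This does not decrease $Y_v$, and it changes the expectation by at most $CL/q$. Hence
\[
\sum_vY_v(t)\le L+C(L+1)/q\qquad\text{for all }t.
\]
If $x$ is in the box, then $A_v$ differs from $\{\xi_v\le t_v(x)\}$ by at most one cell. Lemma~\ref{lem-glue}(2) now gives the first inequality, with $\nu_1(M)\le L+C(L+1)/q+C\theta$.

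The cycle $Z(A')-Z(A'')$ is supported in the closure of one cell, so the second inequality holds with $\nu_2(M)\le C\theta$. The third follows from Lemma~\ref{lem-glue}(3). Take $q$ large and then $\theta$ small.
\end{proof}

It remains to interpolate between corners. In a box put $s_v=N_v(x)-j_v\in[0,1]$; from now on $s_v$ denotes this number. If $Q_{v,i}$ is the next cell at $v$, define
\[
c_v(y)=\pi\big(y_i+s_v(y-y_i)\big)
\]
for $y$ near $y_i$. Let $c_I$ be the composition of the $c_v$ with $v\in I$, in the fixed order, and let $c_\emptyset$ be the identity. Set
\begin{equation}\label{eq-G}
\Delta_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}Z(A+I'),\qquad G(x)=\sum_I(c_I)_\#\Delta_I .
\end{equation}

By Lemma~\ref{lem-glue}(1), $\Delta_I$ is supported in the closure of the next cell of each $v\in I$. So if $I\ne\emptyset$ and $\Delta_I\neq0$, the relevant centers lie within $2R$ of a common point. For small $R$, the map $c_I$ is then defined near $\spt\Delta_I$, moves points by at most $CR$, and satisfies
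\begin{equation}\label{eq-bilip}
\tfrac12s_I|y-y'|\le|c_I(y)-c_I(y')|\le2s_I|y-y'|,\qquad s_I=\prod_{v\in I}s_v .
\end{equation}

When $s_v=0$ the terms with $v\in I$ vanish, because $k\ge1$. When $s_v=1$ the map $c_v$ is the identity, and for $v\notin I$ the sum $\Delta_I+\Delta_{I\cup\{v\}}$ is the cycle $\Delta_I$ of the state $A+\{v\}$. So in every box containing $x$, formula \eqref{eq-G} reduces to the one based at $(\lfloor N_v(x)\rfloor)_v$. Thus $G$ is a well defined flat continuous family of cycles.

By \eqref{eq-bilip} and Lemma~\ref{lem-standard}(3), $G$ has no concentration of mass. Coning off the terms with $I\neq\emptyset$ gives
\begin{equation}\label{eq-close}
\Fl(G(x)-z_v)\le\eta+CR(L+\eta)\qquad\text{for }x,v\in\sigma .
\end{equation}

\section{Concentration of Mass}\label{sec-conc}

The measures $h_\sigma$ need not be small. We remove them by letting the mass attract itself, with a strength that varies slowly over many scales.

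\begin{lem}\label{lem-flow}
Given $\Lambda,\theta>0$ and $\eta\in(0,1)$ there is $r>0$ as follows. To each measure $\nu$ with $\nu(M)\le\Lambda$ one can assign a diffeomorphism $\Psi_\nu$, continuously from the weak to the $C^\infty$ topology, such that
\begin{enumerate}
\item $\Psi_\nu$ is joined to the identity by an isotopy $\Psi_t$, $t\in[0,1]$, of speed at most $\eta$, with $|D\Psi_t|\le1+\eta$;
\item $|D\Psi_\nu(y)|\le\eta$ whenever $\nu(B(y,r))\ge\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\tau$ with $e^{\tau\Lambda}=1+\eta$, and $g_0$ with $2e^{-g_0\theta/2}\le\eta$. Choose $r_0\le\eta/(\Lambda g_0)$ so small that, for $z\in M$, the Hessian on $M$ of $|\cdot-z|^2/2$ is at least $1/2$ in $B(z,r_0)$.

Since $\int_0^{r_0}dt/t=\infty$, there is a smooth $g:[0,\infty)\to[0,g_0]$ which equals $g_0$ on some interval $[0,r_1]$, vanishes on $[r_0,\infty)$, and satisfies $|tg'(t)|\le\tau$. Let $b(y,z)\in T_yM$ be the tangential part of $g(|y-z|)(z-y)$. For a unit vector $e\in T_yM$,
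\begin{equation}\label{eq-onesided}
\langle\nabla_eb(\cdot,z),e\rangle\le\tau-\tfrac12g(|y-z|).
\end{equation}

Solve the mean field equation
\[
\partial_t\Psi_t(y)=\int b(\Psi_t(y),\Psi_t(z))\,d\nu(z),\qquad\Psi_0=\mathrm{id},
\]
and put $\Psi_\nu=\Psi_1$. The kernel is smooth, so Picard iteration and Gronwall's inequality give existence, uniqueness and weakly continuous dependence on $\nu$, as in \cite{Dob}. The maps $\Psi_t$ form the flow of a time dependent vector field which is continuous in $\nu$ in the $C^\infty$ topology. Its length is at most $\Lambda g_0r_0\le\eta$.

By \eqref{eq-onesided}, $|D\Psi_t|\le e^{\tau\Lambda}\le2$. If $r\le r_1/4$ is small, then $\Psi_t(B(y,r))\subset B(\Psi_t(y),r_1)$ for all $t$. When $\nu(B(y,r))\ge\theta$, inequality \eqref{eq-onesided} therefore gives $|D\Psi_1(y)|\le e^{\tau\Lambda-g_0\theta/2}\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-interp}]
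We may assume that $\phi$ is semialgebraic and $\eta<1$. Let $\chi_v$ be the piecewise linear function on $X$ which is $1$ at $v$ and its neighbors and $0$ at the other vertices. The measures
\[
\nu_x=\sum_v\chi_v(x)\|z_v\|
\]
are continuous in $x$ and have total mass at most $\Lambda=CL$. Take $\theta$ from Proposition~\ref{prop-random} and $r$ from Lemma~\ref{lem-flow}. Then take $R$ much smaller than $r$ and $\eta$, and finally $\delta$ from Proposition~\ref{prop-random}.

For $I\ne\emptyset$, the cycle $\Delta_I$ is a sum of at most $2^m$ differences between adjacent corners. By \eqref{eq-discrete} and \eqref{eq-bilip}, for $x\in\sigma$ we have $\|G(x)\|\le\mu+h$, where $\mu(M)\le L+C\eta$, $h(M)\le CL$, and $h$ is carried by the $CR$-neighborhood of $\bigcup_{v\in\sigma}\Omega_v$. Each point $y$ of that neighborhood has $\nu_x(B(y,r))\ge\theta$.

Put $\Phi(x)=(\Psi_{\nu_x})_\#G(x)$. Then
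\[
\mass(\Phi(x))\le(1+\eta)^k(L+C\eta)+C\eta L .
\]
By \eqref{eq-close} and the homotopy formula, $\Fl(\Phi(x)-z_v)\le C(L+1)\eta$. The diffeomorphisms form a compact continuous family, so $\Phi$ is flat continuous and has no concentration of mass. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

Suppose now that a family $\Phi$ has no concentration of mass. In Proposition~\ref{prop-random} we can choose $R$ with $\|\Phi(x)\|(B(y,6R))<\theta/2$ for all $x$ and $y$. We then take a fine triangulation and semialgebraic $z_v$ close to $\Phi(v)$. This gives
\begin{equation}\label{eq-noheavy}
h_\sigma=0\quad\text{for all }\sigma .
\end{equation}
On a very fine grid, the discrete family $x\mapsto Z((\lfloor N_v(x)\rfloor)_v)$ is then $C\eta$-fine in the mass norm, is flat close to $\Phi$, and has mass at most $\sup\mass(\Phi)+C\eta$. Conversely, a family which is fine in mass is fine in the flat norm, so Theorem~\ref{thm-interp} applies to it. This proves the first sentence of Remark~\ref{rmrk-variants}.

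\section{Vortices}

From now on $k=n-2$ and the coefficients are integers. The upper bound is contained in the following:

\begin{prop}\label{prop-upper}
Let $\Phi$ have mass at most $L$ and no concentration of mass, and let $\gamma>0$. For all small $\vare$ there is a family of pairs, on a bundle with $c_1(\LL)=c(\Phi)$, such that for all $x$,
\[
|u_x|\le1,\qquad E_\vare(u_x,\nabla_x)\le2\pi L+\gamma,\qquad\|J(u_x,\nabla_x)-2\pi\Phi(x)\|_*\le\gamma .
\]
\end{prop}

We first observe that continuity of the sections in $L^2$ is enough.

\begin{lem}\label{lem-smooth}
Fix $\vare$. Let $\nabla_x$ be continuous in $C^\infty$, and let $u_x\in W^{1,2}$ be continuous in $L^2$, with $|u_x|\le1$ and bounded energy. Then there is a family of pairs $(u'_x,\nabla_x)$ with $|u'_x|\le1$ for which the increase in energy, and the change of Jacobian in $\|\cdot\|_*$, are uniformly as small as we like.
\end{lem}

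\begin{proof}
Take $u'=e^{-t\nabla^*\nabla}u$ with $t$ small. These sections are continuous in $C^\infty$, and $|u'|\le1$ by the maximum principle. The spectral theorem gives $\|\nabla u'\|_2\le\|\nabla u\|_2$ and $\|u'-u\|_2\le\sqrt t\,\|\nabla u\|_2$. This controls the energy. With $w=u'-u$ we have
\[
j'-j=d\langle w,iu\rangle-\langle w,i\nabla u\rangle+\langle\nabla u',iw\rangle .
\]
The first term is exact and the others are small in $L^1$, so $\|dj'-dj\|_*$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
The connection will depend linearly on the cycle, so that the cancellations in \eqref{eq-G} carry over to it.

\emph{Step 1: a linear vortex.} Fix a profile $(f,\kappa_2)$ as in Example~\ref{ex-vortex}, with energy at most $2\pi+\gamma'$, where $\gamma'=\gamma/(2L+2)$. There is a radial $\kappa\in C_c^\infty(\R^N)$, possibly changing sign, whose two dimensional marginals all equal $\kappa_2$. Indeed, prescribe $\hat\kappa(\zeta)=\hat\kappa_2(|\zeta|,0)$ and apply the Paley--Wiener theorem. Constants $C'$ and $C_*$ may depend on this profile.

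For small $\zeta\in\R^N$ the map $\pi_\zeta(y)=\pi(y+\zeta)$ is a diffeomorphism of $M$. Following de Rham's regularization, define
\[
ST=\int\pi_{\vare\zeta}^*T\ \kappa(\zeta)\,d\zeta .
\]
Averaging Cartan's homotopy formula along the paths $t\mapsto\pi_{t\vare\zeta}$ gives an operator $H$ of degree $-1$ with
\begin{equation}\label{eq-homotopy}
T-ST=dHT+HdT .
\end{equation}
The map $\zeta\mapsto\pi_\zeta(y)$ is a submersion. So $S$ has a smooth kernel, and for $T$ of finite mass,
\begin{equation}\label{eq-kernel}
\begin{aligned}
|ST(y)|&\le C'\vare^{-n}\|T\|(B(y,C_*\vare)),\\
|HT(y)|&\le C'\int_0^1\vare\,(t\vare)^{-n}\|T\|(B(y,C_*t\vare))\,dt .
\end{aligned}
\end{equation}
We enlarge $C_*$ so that $f=1$ on $[C_*,\infty)$. The part of $H$ with $t\ge t_0$ has a smooth kernel, and the rest has norm at most $C'\vare t_0$ from measures to $L^1$. Hence $H$ takes weakly convergent sequences of bounded mass to sequences converging in $L^1$.

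For a flat $k$-plane $Z\subset\R^n$ of multiplicity one, $SZ$ is $\kappa_2$ rescaled by $\vare$, times the normal area form. Also $2\pi HZ=(1-\alpha(r/\vare))\,d\vartheta$. These are the fields of Example~\ref{ex-vortex}.

\emph{Step 2: splitting multiplicities.} For a single cycle, reduction to multiplicity one is a standard step \cite{ABO,PPS}. We need to do it for all states at once.

Fix a small $\eta$, and apply Section~\ref{sec-slice} to approximations of the $\Phi(v)$ of mass at most $L+\eta$, with \eqref{eq-noheavy} in force and $R\le\eta$. Let $\Sigma$ be the union of the supports of the finitely many $Z(A)$. Outside a compact semialgebraic set $\Sigma_0$ of dimension less than $k$, it is a smooth manifold made of finitely many disjoint open cells, on each of which every $Z(A)$ has constant multiplicity. Write
\[
Z(A)=\sum_{l=1}^{\bar l}Z_l(A),
\]
where $Z_l(A)$ has multiplicity $\operatorname{sign}(q)$ on the cells where $Z(A)$ has multiplicity $q$ with $|q|\ge l$, and is zero elsewhere. Each $\partial Z_l(A)$ lies in $\Sigma_0$, and
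\begin{equation}\label{eq-levels}
\sum_l\mass(Z_l(A')-Z_l(A''))=\mass(Z(A')-Z(A'')).
\end{equation}

Choose a compact $k$-manifold with boundary $\Sigma_1\subset\Sigma\setminus\Sigma_0$ of almost full measure. Choose a smooth vector field which vanishes near $\Sigma_0$ and is normal and nonzero along $\Sigma_1$. Let $g_l$ be its flow at time $l\tau$, with $\tau$ very small, and put
\[
\tilde Z(A)=\sum_l(g_l)_\#Z_l(A),\qquad Y=\bigcup_lg_l(\Sigma_1),\qquad E=\bigcup_lg_l\big(\overline{\Sigma\setminus\Sigma_1}\big).
\]
Each $\tilde Z(A)$ is a cycle, and $Y$ is a compact embedded submanifold with $\partial Y\subset E$. Splitting each $Z_l$ along $\Sigma_1$ gives $\tilde Z(A)=Z^Y(A)+Z^E(A)$. Here $Z^E(A)$ is supported in $E$, and $Z^Y(A)$ is a sum of components of $Y$ with multiplicities $\pm1$.

By \eqref{eq-discrete} and \eqref{eq-levels}, for base states and adjacent corners,
\begin{equation}\label{eq-Ymass}
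\mass(Z^Y(A))\le L+3\eta,\qquad\mass(Z^Y(A')-Z^Y(A''))\le2\eta .
\end{equation}
All these chains have mass at most $Kr^k$ in each ball of radius $r$. The constant $K\geq1$ does not depend on $\Sigma_1$, because the $g_l$ are $2$-bi-Lipschitz for small $\tau$. So we may arrange that
\begin{equation}\label{eq-Esmall}
K^2\Hk(E)\le\eta .
\end{equation}

Define $\tilde\Delta_I=\Delta_I^Y+\Delta_I^E$ and $\tilde G(x)$ by \eqref{eq-G}, with $\tilde Z$ in place of $Z$. The passage from $Z$ to $Z_l$ is pointwise. So for $I\neq\emptyset$ these chains still lie in arbitrarily small neighborhoods of the same cells, and $\tilde G$ is again a continuous family. By \eqref{eq-close} it is uniformly within $C(L+1)\eta$ of $\Phi$. In particular $c(\tilde G)=c(\Phi)$ when $\eta$ is small.

\emph{Step 3: the bundle.} For $x$ near any $x_0$, the cycle $\tilde G(x)-\tilde G(x_0)$ is supported in a fixed union of at most $C$ balls of radius $CR$. Merge these into disjoint closed geodesic balls of radius at most $CR$, and take the cone in each. This gives a filling of small mass which is weakly continuous in $x$. Hence, on the stars $O_v$ of a new and much finer triangulation, there are weakly continuous integral currents $V_v(x)$ of small mass with
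\[
dV_v(x)=\tilde G(x)-\tilde G(v).
\]

Apply Definition~\ref{defn-class} to the cycles $\tilde G(v)$. On $O_v\cap O_w$ the current $V_v-V_w-T_{vw}$ is closed and has small mass. So it equals $dq_{vw}(x)$ for a unique integer valued function of small $L^1$ norm. Uniqueness and $BV$ compactness show that $q_{vw}(x)$ is continuous in $L^1$. Uniqueness also gives $q_{vw}+q_{ww'}+q_{w'v}=-q_{vww'}$. Put
\[
P_{iv}(x)=T_{iv}+V_v(x),\qquad p_{iv,jw}(x)=q_{iv,jw}+q_{vw}(x).
\]
Then $dP_{iv}=\tilde G(x)$ and $P_{iv}-P_{jw}=dp_{iv,jw}$. The \v Cech coboundary of $p$ is the integer cocycle \eqref{eq-cocycle}.

For small $\vare$ we can define, on the balls of half the radius,
\[
A_{iv}=2\pi SP_{iv},\qquad e_{iv}=\exp(-2\pi i\,HP_{iv}),\qquad g_{iv,jw}=\exp(2\pi i\,Sp_{iv,jw}).
\]
Since $S$ fixes constants, the $g_{iv,jw}$ are the transition functions of a bundle $\LL$ with $c_1(\LL)=c(\tilde G)$. By \eqref{eq-homotopy}, $Hdp=p-Sp$. As $p$ is integer valued,
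\[
e_{iv}=g_{iv,jw}\,e_{jw},\qquad A_{iv}-A_{jw}=2\pi\,dSp_{iv,jw}.
\]
So we obtain connections $\nabla_x=d-iA_{iv}$, continuous in $C^\infty$, and measurable unit sections $e_x$, continuous in $L^2$.

Near a point outside $\spt\tilde G(x)$ we have $P_{iv}=dq$ with $q$ integer valued. By \eqref{eq-homotopy},
\[
d(q-HP_{iv})=SP_{iv}+H\tilde G(x),
\]
which is bounded there. Thus $e_x$ is locally Lipschitz off $\spt\tilde G(x)$, and
\begin{equation}\label{eq-fields}
\nabla_xe_x=2\pi i\,(H\tilde G(x))\,e_x\ \text{ off }\spt\tilde G(x),\qquad F_{\nabla_x}=2\pi S\tilde G(x).
\end{equation}

\emph{Step 4: the modulus.} For each box $b$ choose a continuous $\chi_b:X\to[0,1]$ equal to $1$ on the box. Call $b$ \emph{active} at $x$ if $\chi_b(x)>0$. We take the supports so close to the boxes that the boxes active at any $x$ have a common point. There are then at most $C$ of them, and their base states are joined by at most $2(m+1)$ steps between adjacent corners.

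Extend the parameters $s_v$ of each box to $X$ by truncating $N_v-j_v$ to $[0,1]$. If $A$ is the base state of $b$, put
\[
\mathcal P_b(x)=\spt\tilde Z(A)\cup\bigcup_{I\ne\emptyset}c_I(\spt\tilde\Delta_I).
\]
This compact set varies continuously in the Hausdorff distance. With $\dist(y,\emptyset)=\infty$, define
\[
d_x(y)=\min_b\big\{\dist(y,\mathcal P_b(x))+C_*\vare(1-\chi_b(x))\big\},\qquad u_x=f(d_x/\vare)\,e_x .
\]
Inactive boxes do not affect $u_x$. The function $d_x$ is $1$-Lipschitz where finite, and $d_x\le\dist(\cdot,\spt\tilde G(x))$. The sections $u_x$ are continuous in $L^2$. Let
\[
\Theta(y)=\sup_{r\le C_*\vare}r^{-k}\|\tilde G(x)\|(B(y,r)).
\]
By \eqref{eq-bilip}, $\Theta\le CK$. By \eqref{eq-kernel},
\[
|S\tilde G(x)|\le C'\Theta/\vare^2,\qquad|H\tilde G(x)|\le C'\Theta/\dist(\cdot,\spt\tilde G(x)).
\]
Since $f(t)\le C't$, it follows from \eqref{eq-fields} that $u_x$ is Lipschitz, and that the energy density is at most
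\begin{equation}\label{eq-crude}
C'(1+\Theta^2)\,\vare^{-2}.
\end{equation}

\emph{Step 5: the energy.} Fix $x$ in a box with base state $A$. Below, $o(1)$ refers to $\vare\to0$ and is uniform in $x$, since only finitely many chains are involved.

Because $Y$ is compact and embedded, there is $r_Y>0$ such that $\Hk(Y\cap B(y,r))\le Cr^k$ for $r\le r_Y$, with $C$ independent of $Y$. A \emph{piece} is a nonempty index set $I$ of an active box. Call it \emph{tiny} if $s_I\le4C_*\vare/r_Y$. We divide $M$ into three regions.

The first is the $2C_*\vare$-neighborhood of the union of $E$, the sets $c_I(\spt\Delta^E_I)$ for all pieces, and the sets $c_I(\spt\tilde\Delta_I)$ for tiny pieces. A tiny piece contributes volume $O(\vare^n)=o(\vare^2)$. The maps $c_I$ are $2$-Lipschitz, so by Lemma~\ref{lem-standard}(4) this region has volume at most $C'(\Hk(E)+o(1))\vare^2$. By \eqref{eq-crude} and \eqref{eq-Esmall} its energy is at most $C'\eta+o(1)$.

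The second consists of the remaining points within $2C_*\vare$ of some $c_I(\spt\Delta_I^Y)$, or of $\spt(Z^Y(A')-Z^Y(A))$ for the base state $A'$ of an active box. By \eqref{eq-Ymass} its volume is at most $C'(\eta+o(1))\vare^2$. Near such a point, $\tilde G(x)$ consists only of $Z^Y(A)$ and of chains $(c_I)_\#\Delta_I^Y$ which are not tiny. Each $\Delta_I^Y$ has multiplicity at most $2^{m+1}$ on $Y$. So \eqref{eq-bilip} and the choice of $r_Y$ give $\Theta\le C$. The energy of this region is also at most $C'\eta+o(1)$.

In the third region, $\tilde G(x)$ and all active sets $\mathcal P_b(x)$ agree, within distance $C_*\vare$, with the multiplicity one submanifold $Y_A=\spt Z^Y(A)$, away from its boundary. There $|u_x|=f(\dist(\cdot,Y_A)/\vare)$, and the fields \eqref{eq-fields} are those of $Z^Y(A)$. The energy density vanishes at distance more than $C_*\vare$ from $Y_A$. Rescale by $1/\vare$ at an interior point of $Y_A$. The manifolds become flat, and the maps $\pi_{t\vare\zeta}$ become translations by the tangential part of $t\zeta$. So the fields converge, off the limit plane, to the model fields of Step 1. The rescaled energy density is bounded by \eqref{eq-crude}. Dominated convergence in normal coordinates bounds the energy of this region by $(2\pi+\gamma')\Hk(Y_A)+o(1)$.

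Adding the three contributions,
\[
E_\vare(u_x,\nabla_x)\le(2\pi+\gamma')(L+3\eta)+C'\eta+o(1).
\]
The constant $C'$ does not depend on $\eta$, so this is less than $2\pi L+\gamma$ for small $\eta$ and $\vare$.

Finally $j=2\pi|u_x|^2H\tilde G(x)$, and $\|H\tilde G(x)\|_{L^1}=O(\vare)$. By \eqref{eq-homotopy} and \eqref{eq-fields}, $\|J(u_x,\nabla_x)-2\pi\tilde G(x)\|_*=O(\vare)$. Since $\tilde G$ is close to $\Phi$, Lemma~\ref{lem-smooth} completes the proof.
\end{proof}

\section{Convergence of the Widths}\label{sec-limit}

For the lower bound we turn a family of pairs into a family of cycles. We must check that its class is correct, including the torsion part. This follows from a rigidity statement:

\begin{lem}\label{lem-rigid}
Given $\Lambda$ there is $\delta_1=\delta_1(M,\Lambda)>0$ as follows. Let $(u_x,\nabla_x)$ and $(u'_x,\nabla'_x)$ be families of pairs on $\LL$ and $\LL'$, with $|u_x|,|u'_x|\le1$ and with Jacobians $J_x$ and $J'_x$. Suppose that for some $\vare,\vare'\le\delta_1$ and all $x$,
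\[
E_\vare(u_x,\nabla_x)\le\Lambda,\qquad E_{\vare'}(u'_x,\nabla'_x)\le\Lambda,\qquad\|J_x-J'_x\|_*\le\delta_1 .
\]
Then $c_1(\LL)=c_1(\LL')$.
\end{lem}

\begin{proof}
The connection $D=\nabla-ij$ has curvature $J$. Put $w=\frac12(3-|u|^2)u$, so that $|u|\le|w|\le1$. Writing $u$ in polar form gives
\[
|Dw|\le\tfrac32(1-|u|^2)|\nabla u| .
\]
Hence $\|Dw\|_{L^1}+\|1-|w|\|_{L^1}\le C(\Lambda+1)\vare$. Define $D'$ and $w'$ in the same way.

The induced connection on $\LL\otimes\LL'^*$ has curvature $\omega=J-J'$ along $M$. Its periods are small and lie in $2\pi\Z$, so they vanish. Thus $\omega=d\beta$ with $\beta=d^*\Delta^{-1}\omega$. The operator $d^*\Delta^{-1}$ is compact from measures to $L^1$, while $\omega$ is bounded in $L^1$ and small in $\|\cdot\|_*$. So $\|\beta\|_{L^1}\to0$ uniformly as $\delta_1\to0$.

Adding $i\beta$ gives flat connections $\hat D_x$ on $\LL\otimes\LL'^*$. The sections $\hat w_x=w_x\otimes\overline{w'_x}$ satisfy
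\[
\|\hat D_x\hat w_x\|_{L^1}+\|1-|\hat w_x|\|_{L^1}\to0\quad\text{uniformly as }\delta_1\to0 .
\]
The sections $e^{-\hat D_x^*\hat D_x}\hat w_x$ form a continuous section over $M\times X$. We claim that it has no zeros when $\delta_1$ is small, so that $\LL\otimes\LL'^*$ is trivial.

Otherwise take a sequence of pairs $(\hat w,\hat D)$ on $M$ for which this section has a zero, with $\delta_1\to0$. Flat Hermitian line bundles on $M$ form a finite union of compact tori. After passing to a subsequence and changing gauge, the connections converge smoothly on a fixed bundle. By $BV$ compactness the sections $\hat w$ converge in $L^1$ to a parallel section of unit length. Their images under the heat operators converge uniformly to that same section, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $c(\Phi)=c$. Apply Theorem~\ref{thm-interp} to the restriction of $\Phi$ to a fine triangulation. This gives a family of the same class with no concentration of mass, and with an arbitrarily small increase in the mass bound. Proposition~\ref{prop-upper} then yields
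\[
\limsup_{\vare\to0}W_\vare(c)\le2\pi W(c).
\]

Conversely, fix $L$ and a small $\eta$, and suppose $W_\vare(c)<2\pi L$. Replacing $u$ by $u/\max\{1,|u|\}$ does not increase energy. So by Lemma~\ref{lem-smooth} there is a family of pairs with $|u_x|\le1$ and energy at most $2\pi L$.

Let $\delta$ be given by Theorem~\ref{thm-interp}. Choose $\delta'\le\eta$ so that integral cycles of mass at most $L$ which are $3\delta'$-close in $\|\cdot\|_*$ are $\delta$-close in $\Fl$. By Theorem~\ref{thm-PPS} and a contradiction argument, if $\vare$ is small then each $J_x/2\pi$ is within $\delta'$ of an integral cycle $z_x$ of mass at most $L$. How small $\vare$ must be depends only on $M$, $m$, $L$, $\eta$ and the bundles $\LL|_{M\times\{x\}}$.

Triangulate $X$ so finely that $J_x/2\pi$ varies by at most $\delta'$ on each simplex. Then the $z_v$ are $\delta$-fine. Theorem~\ref{thm-interp} gives a family $\Phi$ with no concentration of mass such that
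\[
\mass(\Phi(x))\le L+\eta,\qquad\|J_x-2\pi\Phi(x)\|_*\le C\eta .
\]
Apply Proposition~\ref{prop-upper} to $\Phi$, with $\gamma=\eta$ and a sufficiently small $\vare'$. We obtain a second family of pairs, on a bundle with first Chern class $c(\Phi)$. Its energy is at most $2\pi L+1$, and its Jacobians are within $C\eta$ of the $J_x$. If $\eta$ and $\vare$ are small, Lemma~\ref{lem-rigid} gives $c(\Phi)=c$.

Therefore $W(c)\le L+\eta$, and so $2\pi W(c)\le\liminf_{\vare\to0}W_\vare(c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-spectrum}]
The upper bound follows by taking an infimum. For the lower bound, restriction to the $2p$-skeleton of $X$ is injective on $H^{2p}$. That skeleton embeds piecewise linearly in $[0,1]^{4p+1}$, where it is a retract of a cubical neighborhood. Pulling back by the retraction, we may assume $m=4p+1$. Since $c_0$ is fixed, the threshold on $\vare$ in the preceding proof is then independent of $X$ and $c$.
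\end{proof}

It remains to check the statement about base points in Remark~\ref{rmrk-variants}. After a reparametrization, a based family is constant near the base point, with value the zero cycle or the pair $(1,d)$. For a discrete family we add a collar of zero cycles. Near the base point we take all the cycles $z_v$ and all their fillings to be zero. Each construction above then returns the zero cycle, or a pair gauge equivalent to $(1,d)$, at the base point. So both inequalities hold for based families, which gives the conjecture in the form stated in \cite{PPS}.

\end{document}
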